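\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\renewcommand{\P}{\mathbf P}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bE}{\mathbf E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sX}{\mathscr X}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
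\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\title[Purely inseparably uniruled K3 surfaces]{Characteristics without purely inseparably uniruled K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for every prime $p$ that splits completely in a certain number field, no K3 surface of characteristic $p$ is the image of a ruled surface under a purely inseparable rational map. The statement covers every K3 surface, Kummer surfaces included, and maps of every degree. In these characteristics there are unirational K3 surfaces, but none has a purely inseparable parametrization, and there are no Zariski K3 surfaces at all.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A surface $X$ over $k$ is \emph{purely inseparably uniruled} if there are a curve $T$ and a dominant purely inseparable rational map $\P^1\times T\dashrightarrow X$. The basic examples are the \emph{Zariski surfaces}, which receive such a map of degree $p$ from a rational surface. We prove that in many characteristics K3 surfaces never arise in this way.

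\begin{thm}\label{main}
There is a number field $\mathfrak K$ with the following property. If $p$ splits completely in $\mathfrak K$, then no K3 surface over $k$ is purely inseparably uniruled.
\end{thm}

These primes have positive density. Some condition on $p$ is necessary: all supersingular K3 surfaces are Zariski surfaces for $p=2$ \cite{RS78}, and all supersingular Kummer surfaces are for odd $p\not\equiv1\pmod{12}$ \cite[Theorem 1.3]{KS}.

\begin{cor}\label{maincor}
Suppose that $p$ splits completely in $\mathfrak K$.
\begin{enumerate}
\item A smooth projective surface related to a K3 surface by a dominant purely inseparable rational map, in either direction, has nonnegative Kodaira dimension.
\item No K3 surface over $k$ is a Zariski surface.
\item Every supersingular K3 surface of Artin invariant at most $9$ is unirational, and each of its parametrizations by $\P^2$ has separable degree greater than $1$.
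\end{enumerate}
\end{cor}

The unirationality in (3) is due to Shioda for Kummer surfaces \cite{Sh77} and to Zou in general \cite{Zou}. The rest is immediate from the theorem, since a purely inseparable map can be reversed up to a power of Frobenius.

Our proof does not make $\mathfrak K$ explicit. It also does not decide whether surfaces of Artin invariant $10$ are unirational, which is the remaining case of Artin's conjecture.

\subsection{Outline}
A purely inseparable map is a tower of quotients by foliations. In Section \ref{towers} we choose a shortest tower ending in a rational surface, and we spend the rest of the paper ruling out its first foliation. Sections \ref{cones} and \ref{elliptic} reduce to the case in which the canonical class of this foliation is big. If its volume is large, Sections \ref{radial} and \ref{cover} show that the foliation comes from an Euler vector field on an abelian surface. We exclude these in Section \ref{second} by studying the next step of the tower. The foliations of small volume form a bounded family over $\Z$, and Section \ref{proof} handles them with the classification of complex foliations.

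\subsection{History}
Lieblich \cite{Lieblich} constructed rational curves in the moduli of supersingular K3 surfaces by twisting elliptic fibrations. Such families underlie the attempt in \cite{Liedtke} to spread unirationality from Kummer surfaces to all supersingular K3 surfaces through purely inseparable maps. Bragg and Lieblich \cite{BL} showed that the purely inseparable multisections needed for this are absent on a very general surface. Their obstruction concerns multisections of elliptic fibrations rather than arbitrary maps. Zou's proof \cite{Zou} uses the same families with separable multisections.

The work closest to Theorem \ref{main} is that of Katsura and Sch\"utt \cite{KS}, who construct Zariski K3 surfaces from quotients of abelian surfaces and of products of curves. Their constructions are among the cases that force conditions on $p$ below. They ask whether all supersingular K3 surfaces, or at least all supersingular Kummer surfaces, are Zariski surfaces \cite[Question 1.2]{KS}. For our primes, none is.

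Several tools are borrowed. The use of unstable bundles follows Bogomolov, Reider \cite{Reider} and Lazarsfeld \cite{Laz}, with Mukai's bound for simple sheaves \cite{Mukai} in place of Bogomolov's inequality. The Wronskian in Section \ref{radial} is familiar from the theory of jet differentials. The structures met in Section \ref{cover} are relatives of Moret-Bailly's pencil \cite{MB} and of Hoshi's Frobenius-projective structures \cite{Hoshi}.

\subsection{Conventions}
A quantity is \emph{bounded} if its absolute value is at most a constant independent of $p$ and of the surface. The constants in $O(\cdot)$ are of the same kind. We always take $p$ larger than the finitely many bounded quantities that occur. We also assume that $p\equiv1$ modulo $12$ and modulo the determinant of every root lattice of rank at most $21$. Both requirements are met by putting enough roots of unity in $\mathfrak K$. Standard facts on K3 surfaces can be found in \cite{Huy}.

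\section{A few remarks on towers of foliations}\label{towers}

Let $\cK$ be the function field of a surface. A prime divisor $E$ on a normal projective model of $\cK$ has a valuation $w_E$. A \emph{b-divisor} is a family of Weil $\Q$-divisors on all such models, compatible with pushforward. Its member on a model is its \emph{trace} there. A $\Q$-Cartier divisor on one model defines a b-divisor by pullback, and we call these \emph{Cartier}.

Any b-divisor can be intersected with a Cartier one, on a model carrying the latter. We write $D\leq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective b-divisor. Pullback along a finite field extension multiplies intersection numbers by the degree, and we omit it from the notation.

An ideal $\mathfrak c$ of finite colength on a smooth model defines a Cartier b-divisor $[\mathfrak c]=\sum w_E(\mathfrak c)E$. It is orthogonal to the divisors from that model, and $-[\mathfrak c]^2$ is the multiplicity $e(\mathfrak c)$.

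A nonzero $k$-derivation $u$ of $\cK$ defines a foliation, whose canonical b-divisor is
$$\bL(u)=-\sum_E\min\{w_E(ug):w_E(g)\geq0\}\,E.$$
If $L$ is its trace on a smooth model $Z$, then $u$ defines a section $v$ of $T_Z\otimes L$ with isolated zeros. We have $\bL(u)=L-\sum a_EE$, where $a_E$ is the order of vanishing along $E$ of the local vector field $v$.

\begin{lem}\label{order}
Suppose that $u^p=hu$ with $h\neq0$. Write $u=t^au'$, where $t$ is a uniformizer at $E$ and $u'$ is regular and nonzero along $E$. Then $a\leq w_E(h)/(p-1)+1$. If $t$ divides $u'(t)$, then $a\leq w_E(h)/(p-1)$.
\end{lem}
\begin{proof}
For $g\neq0$ we have
\begin{equation}\label{dlog}
u'(g)/g=w_E(g)\,u'(t)/t+(\text{a function regular along }E).
\end{equation}
So $u$ raises valuations by at least $a-1$, and by at least $a$ if $t$ divides $u'(t)$. Apply this to $u^{p-1}(ug)=h\cdot ug$.
\end{proof}

The induction requires a class slightly larger than that of K3 surfaces.

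\begin{defn}
A surface is \emph{admissible} if it is a K3 surface, or if it is a relatively minimal elliptic surface over $\P^1$ with $\chi(\sO)=2$, constant $j$-invariant, and all fiber multiplicities powers of $p$.
\end{defn}

Suppose that a K3 surface is purely inseparably uniruled by $\P^1\times T$. It then dominates a Frobenius twist of $\P^1\times T$, so $T$ is rational. Hence there is a dominant purely inseparable rational map
$$X\dashrightarrow\P^2$$
with $X$ admissible. \emph{For the rest of the paper we fix such a map of the least possible degree $p^r$.} Admissible surfaces are not rational, so $r\geq1$. We will reach a contradiction.

Put $\cK_0=k(X)$. By minimality there is $b\in k(\P^2)\setminus\cK_0^p$. The field $\cK_i=\cK_0^{p^i}(b)$ has index $p^i$ in $\cK_0$, so $\cK_r=k(\P^2)$. All the $\cK_i$ are unirational. Minimality also gives
\begin{equation}\label{minimal}
\cK_1\text{ has no admissible model.}
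\end{equation}
Complete $b$ to a $p$-basis $x,b$ of $\cK_0$. Then $x^{p^i},b$ is a $p$-basis of $\cK_i$, and the derivation $u_i=\partial/\partial(x^{p^i})$ has kernel $\cK_{i+1}$. Moreover
\begin{equation}\label{frob}
u_{i+1}(g^p)=(u_ig)^p\qquad(g\in\cK_i),
\end{equation}
because both sides are derivations of $\cK_i^p$ over $\cK_{i+1}^p$ with the same value on $x^{p^{i+1}}$.

Let $\bK_i$ be the canonical b-divisor of $\cK_i$, let $\bL_i=\bL(u_i)$, and let $H$ be a line in $\P^2$.

\begin{lem}\label{negative}
We have $\bK_{i+1}\sim\bK_i+(p-1)\bL_i$. If $i\leq r$ and $\bK_i\cdot H\geq0$, then $\bL_i\cdot H<0$. In particular, $\bL_0\cdot H<0$.
\end{lem}
\begin{proof}
The first statement is the canonical bundle formula for the quotient by a vector field \cite{RS76}, applied on every smooth model. Equation \eqref{frob} gives $\bL_{i+1}\geq p\bL_i$. So if $\bK_i\cdot H$ and $\bL_i\cdot H$ are both nonnegative, the same holds at all later stages. This contradicts $\bK_r\cdot H<0$. Finally, $\bK_0\geq0$ because $\chi(\sO_X)=2$.
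\end{proof}

\begin{lem}\label{hodge}
Suppose that $\bL_i\cdot H<0$.
\begin{enumerate}
\item If $D\leq\bL_i$ is Cartier and has positive intersection with some nef divisor, then $D^2\leq0$. The same holds over any finite extension of $\cK_i$.
\item Let $L$ be the trace of $\bL_i$ on a smooth model $Z$ of $\cK_i$. If $L$ has positive intersection with some nef divisor, then $K_Z\cdot L\leq c_2(Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), if $D^2>0$ then $D$ lies in the positive cone, so $D\cdot H\geq0$ by the Hodge index theorem. For (2), let $\mathfrak a$ be the ideal of zeros of the section of $T_Z\otimes L$. Then $L-[\mathfrak a]\leq\bL_i$, and
$$(L-[\mathfrak a])^2=L^2-c_2(T_Z\otimes L)=K_Z\cdot L-c_2(Z).$$
Now apply (1).
\end{proof}

From now on $L$ is the trace of $\bL_0$ on $X$, and $v\in\HH^0(X,T_X\otimes L)$ is the corresponding section.

\section{Cones and double points of K3 surfaces}\label{cones}

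If $X$ is a K3 surface, then it has Picard number $22$, being unirational \cite{Sh74}. The discriminant group of $\NS(X)$ is then $(\Z/p)^{2\sigma}$ with $\sigma\geq1$ \cite{Ar74}.

\begin{lem}\label{cone}
The nef cone of a K3 surface of Picard number $22$ is the closed convex cone generated by the fibers of its elliptic fibrations.
\end{lem}
\begin{proof}
Let $x$ span an extremal ray. If $x^2>0$, the nef cone is locally polyhedral at $x$, so the $(-2)$-curves orthogonal to $x$ span a root lattice of rank $21$. Its determinant is prime to $p$. The discriminant group of the N\'eron--Severi lattice would then be cyclic, which it is not. Thus $x^2=0$.

The automorphism group has a rational polyhedral fundamental domain on the cone spanned by the rational nef classes \cite{LM}. Let $y=\sum t_ie_i$ be an ample class in this domain, where the $e_i$ are its integral generators and $t_1$ is the largest coefficient. If $e_1^2>0$, then $y^2\geq t_1^2$, and we let $F$ be a fixed elliptic fiber. If $e_1^2=0$, then $y^2\geq t_1(e_1\cdot y)$, and we let $F$ be the fiber proportional to $e_1$. In both cases $F\cdot y\leq\gamma\sqrt{y^2}$, with $\gamma$ depending only on the surface.

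Such an $F$ therefore exists for every ample $y$. As $y$ tends to $x$, a limit of the rays of these fibers is nef and orthogonal to $x$. It is therefore the ray of $x$.
\end{proof}

\begin{cor}\label{semistable}
Suppose that $X$ is a K3 surface. Let $V$ be a vector bundle whose restriction to every smooth elliptic fiber is an iterated extension of trivial bundles. Then $-c_1(V')$ is pseudoeffective for every subsheaf $V'\subset V$. This applies to $T_X$ and to its tensor and symmetric powers. In particular, $L$ is pseudoeffective.
\end{cor}
\begin{proof}
Restricting to a general fiber $F$ gives $c_1(V')\cdot F\leq0$. Apply Lemma \ref{cone}.
\end{proof}

An \emph{ADE configuration} on a K3 surface is a union $D$ of $(-2)$-curves, possibly empty, with negative definite intersection matrix. It has at most $21$ components. It contracts to rational double points of a projective surface $X'$, whose smooth locus is the complement $U$ of $D$. Since $p$ is large, these points are \'etale-locally quotients $\mathbf A^2/G_i$, with $G_i\subset\operatorname{SL}_2$ of bounded order \cite{Ar77}.

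A rational $1$-form is regular along a divisor as soon as its pullback to a tame cover is. Hence $1$-forms on $U$ extend across $D$. A K3 surface has no global $1$-forms \cite{RS76}, so
\begin{equation}\label{noforms}
\HH^0(U,\Omega^1)=\HH^0(U,T_U)=0.
\end{equation}

Let $U_1\to U$ be a connected finite \'etale cover. By purity, the normalization of $X'$ in $U_1$ is locally a quotient of the plane by a subgroup of some $G_i$. Its minimal resolution has trivial canonical bundle. So this normalization is either an abelian surface or another contraction of a K3 surface.

\begin{lem}\label{cyclic}
Suppose that $T_U$ contains an invertible subsheaf $\Lambda$ that is numerically trivial on $X'$. Then $X'=A/\mu_m$, where $A$ is an abelian surface, the cover is \'etale over $U$, and $m$ divides the determinant of $D$.
\end{lem}
\begin{proof}
An extension of $\Lambda$ to the K3 surface is a rational combination of the components of $D$. So $\Lambda$ has finite order $m$ dividing the determinant. The associated cyclic cover of $U$ carries a nonzero vector field, and \eqref{noforms} excludes the K3 alternative.
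\end{proof}

\section{Elliptic and linear foliations}\label{elliptic}

\begin{lem}\label{fiber}
Let $F$ be the fiber of an elliptic fibration on $X$, taken to be the given one if $X$ is not a K3 surface. Then $L\cdot F>0$.
\end{lem}
\begin{proof}
On a general fiber, $T_X$ is an extension of $\sO$ by $\sO$, so $L\cdot F\geq0$. Suppose that $L\cdot F=0$. The foliation is then either tangent to the generic fiber $X_\eta/k(s)$ or everywhere transverse to it.

In the tangent case, $\cK_1$ is the function field of the Frobenius twist $X_\eta^{(p)}$ over $k(s)$. In the transverse case, $u_0/u_0(s)$ is a regular lift of $d/ds$ whose $p$th power vanishes. By Cartier descent, $X_\eta$ is then the base change of a genus one curve over $k(s^p)$ with function field $\cK_1$. In particular $j$ is a $p$th power of degree at most $24$, hence constant.

Suppose that $j$ is constant, in either case. The local exponents of the minimal discriminant of the Jacobian are determined by their residues modulo $12$. They are unchanged by Frobenius base change, as $p\equiv1\pmod{12}$. An elliptic surface and its Jacobian have the same $\chi(\sO)$, so the relatively minimal model of $\cK_1$ has $\chi(\sO)=2$. A purely inseparable extension changes fiber multiplicities only by powers of $p$. This model is therefore admissible, contrary to \eqref{minimal}.

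It remains to treat the tangent case with $j$ nonconstant. Here $X$ is a K3 surface. Generate the foliation by a translation-invariant field $u$ on $X_\eta$. Then $u^p=hu$, where $h\in k(s)^\times$ is the Hasse invariant. For a point $q\in\P^1$ with uniformizer $\pi$, we define $m_q$ so that $u$ vanishes to order at most $m_qw_E(\pi)$ along every $E$ over $q$.

If the fiber is smooth, write $u=\pi^{m_q}u'$ with $u'$ nowhere zero near the fiber. Then $(p-1)m_q\leq\ord_qh$, and the inequality is strict for a supersingular fiber.

If the fiber is singular, put $m_q=\ord_q(h)/(p-1)+1/p$. This works by Lemma \ref{order}. Indeed, when $t$ does not divide $u'(t)$, equation \eqref{dlog} and $u\pi=0$ show that $p$ divides $w_E(\pi)$.

There are at most $24$ singular fibers and at least $\lfloor p/12\rfloor-24$ smooth supersingular ones. Hence $\sum m_q<0$ and $\bL_0\geq0$. This contradicts Lemma \ref{negative}.
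\end{proof}

\begin{prop}\label{big}
The surface $X$ is a K3 surface, and $L$ is big.
\end{prop}
\begin{proof}
If $X$ is not a K3 surface, it has a multiple fiber. The canonical bundle formula \cite{BM} gives $K_X\equiv\gamma F$ with $\gamma\geq1/2$. Also $p$ divides $L\cdot F$, which is positive. Lemma \ref{hodge}(2) then gives $p/2\leq24$, which is false.

So $X$ is a K3 surface, and by Corollary \ref{semistable} there is a Zariski decomposition $L=P+N$. If $P\neq0$ and $P^2=0$, then $P$ is proportional to an elliptic fiber $F$ with $L\cdot F=0$. This is excluded by Lemma \ref{fiber}.

Suppose that $P=0$. Apply Lemma \ref{cyclic} to the support of $N$. The foliation pulls back to one generated by a constant vector field on $A$, so its quotient is an abelian surface $B$, and $\cK_1=k(B)^{\mu_m}$. The characters of $\mu_m$ on $\operatorname{Lie}A$ are $\chi$ along the foliation and $\chi^{-1}$ on the quotient. Those on $\operatorname{Lie}B$ are $\chi^p=\chi$ and $\chi^{-1}$. Thus $B/\mu_m$ has rational double points and trivial canonical bundle. Being unirational, it is birational to a K3 surface. This contradicts \eqref{minimal}.
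\end{proof}

We keep the notation $L=P+N$. Let $\Gamma$ be a $(-2)$-curve. The bundle $T_X|_\Gamma$ is an extension of $\sO(-2)$ by $\sO(2)$, and $v|_\Gamma\neq0$. Hence $L\cdot\Gamma\geq-2$, and $v$ has at most $L\cdot\Gamma+2$ zeros on $\Gamma$.

The support of $N$ is an ADE configuration, and $N\cdot\Gamma\geq-2$ for each of its components. The inverse of a Cartan matrix has nonnegative entries, so the coefficients of $N$ have bounded size and bounded denominators. In particular, $L^2=P^2+O(1)$.

\section{Radial zeros and connections}\label{radial}

A zero of $v$ is \emph{radial} if the linear part of $v$ there is a nonzero scalar. The zero scheme of $v$ has length $L^2+24$.

\begin{prop}\label{almost}
The nonradial zeros of $v$ have bounded total length.
\end{prop}
\begin{proof}
At a zero $z$, write $v=f\partial_x+g\partial_y$. Let $\mu$ be the colength of $\mathfrak a=(f,g)$ and $\nu$ its order. On the blowup of $z$, the trace of $\bL_0$ is $L-aE$ with $a\geq\nu-1$. Lemma \ref{hodge}(2) gives $a\leq25$, so $\nu<p$.

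Put
$$W=f\,v(g)-g\,v(f),\qquad\mathfrak b=\mathfrak a^3+(W),\qquad\delta_z=\mu-e(\mathfrak b)/9\geq0.$$
Multiplying $v$ by a function multiplies $W$ by its cube. Hence $3a_E\leq w_E(\mathfrak b)$ for every $E$ over $z$. Lemma \ref{hodge}(1), applied to $L-\frac13\sum_z[\mathfrak b]$, gives
$$\sum_z\delta_z\leq24.$$
It now suffices to show that $\mu\leq(3\delta_z+1)^2$, and that $\delta_z\geq1/3$ when $z$ is not radial.

Let $\tau$ be an indeterminate and $h=g-\tau f$. After a linear change of coordinates, $h$ is a unit times $\prod_{i=1}^\nu(y-y_i)$. Since $\nu<p$, the $y_i$ are Puiseux series in $x$ over $k(\tau)^{\rm sep}$, with exponents at least $1$ and denominators prime to $p$. Differentiating $h(x,y_i)=0$ with respect to $\tau$ and $x$ gives $f=h_y\,\partial_\tau y_i$ and $h_x=-h_yy_i'$ on the $i$th branch. On that branch $W=f^2(h_x+\tau h_y)$, so
$$W/f^3=(\tau-y_i')/\partial_\tau y_i.$$
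Now $\mu=\sum_i\ord_xf(x,y_i)$, and $e(\mathfrak b)$ is at most the colength of $(h^3,W+\tau'f^3)$ for a second indeterminate $\tau'$. Therefore
\begin{equation}\label{defect}
3\delta_z\geq\sum_i\max\{0,\ \ord_x\partial_\tau y_i-\ord_x(\tau-y_i')\}.
\end{equation}

Let $\kappa_i\geq1$ be the least exponent in $y_i$ whose coefficient is not in $k$. If $y_i'(0)\neq\tau$, the $i$th term of \eqref{defect} is at least $\kappa_i$. If $y_i'(0)=\tau$, then $\kappa_i=1$. The latter happens for at most one $i$, because the leading form of $h$ is linear in $\tau$. Hence
$$\nu\leq\sum_i\kappa_i\leq3\delta_z+1.$$
If $\delta_z<1/3$, then $\nu=1$ and $y_1'(0)=\tau$. This says that $z$ is radial.

Finally, for general $\tau_0\in k$ the series $g-\tau_0f$ has $\nu$ Puiseux roots with coefficients in $k$. Each differs from $y_i$ in order at most $\kappa_i$. Since $g-\tau_0f=(\tau-\tau_0)f$ on the $i$th branch, we get $\ord_xf(x,y_i)\leq\nu\kappa_i$. Summing over $i$ gives $\mu\leq(3\delta_z+1)^2$.
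\end{proof}

Fix a nonzero $2$-form $\omega$ on $X$. A connection on the tangent bundle is \emph{symplectic} if it is torsion-free and preserves $\omega$.

\begin{prop}\label{connection}
There is a constant $c_0$ such that, if $P^2>c_0$, there is an ADE configuration $D$ with complement $U$ having the following properties.
\begin{enumerate}
\item The degree of $L$ on each component of $D$ is bounded, and $U$ contains $L^2+O(1)$ radial zeros.
\item There are a symplectic connection on $T_U$, a flat connection with zero $p$-curvature on $L|_U$, and a section $e\in\HH^0(U,L)$, such that
\begin{equation}\label{system}
\nabla v=e\cdot\id,\qquad\nabla e=\operatorname{Ric}(\,\cdot\,,v).
\end{equation}
Here $\operatorname{Ric}_{il}=\sum_kR_{ik}{}^k{}_l$, where $R$ is the curvature of $T_U$.
\end{enumerate}
\end{prop}
\begin{proof}
Divide the bundle of $1$-jets of $T_X\otimes L$ by the subbundle $\id\otimes L$ of $\Omega^1_X\otimes T_X\otimes L$, and twist by $L^{-1}$. This gives an extension
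$$0\to\End(T_X)/\sO\to\sA\to T_X\to0$$
with $c_1(\sA)=0$ and $c_2(\sA)=120$. The conclusion of Corollary \ref{semistable} holds for $\sA$, since $\End(T_X)/\sO\cong\Sym^2T_X$.

The jet of $v$ is a map $L^{-1}\to\sA$ with isolated zeros, and it vanishes at every radial zero. Let $\sE$ be the double dual of its cokernel. Then $c_1(\sE)=L$. Passing to the double dual raises $\ch_2$ by at least $1$ at each radial zero, so Proposition \ref{almost} gives
$$2\ch_2(\sE)\geq-240-L^2+2L^2-O(1)=P^2-O(1).$$

Filter $\sE$ with torsion-free quotients $G_1,G_2,\dots$ that are slope stable for $P$, with nonincreasing slopes. Let $r_i$ be their ranks and $d_i=c_1(G_i)\cdot P$. The last $G_i$ is generically a quotient of $\sA$, so all $d_i\geq0$. Also $\sum d_i=P^2$. The double dual $G$ of $G_i$ is simple, so $\chi(G,G)\leq2$. By Riemann--Roch this gives $2\ch_2(G_i)\leq c_1(G_i)^2/r_i$. The Hodge index theorem now yields
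$$P^2-O(1)\leq\sum_i\frac{d_i^2}{r_iP^2}\leq\frac{d_1}{r_1}.$$
For large $P^2$ this forces $r_1=1$. The line bundle $G_1$ has positive degree, so it does not map into $\End(T_X)/\sO$. It therefore maps nontrivially to $(T_X/L^{-1})^{\vee\vee}=L$. Thus $G_1=L(-D_1)$ with $D_1$ effective and $P\cdot D_1$ bounded.

Let $D$ be the support of $D_1$ and $U$ its complement. On $U$, away from the zeros of $v$, we have $\sE=\End(T_X)/\sO\oplus G_1$. This gives a retraction $\sA\to\End(T_X)/\sO$ that kills the jet of $v$, and it extends to all of $U$.

Such retractions correspond to pairs consisting of a symplectic connection on $T_U$ and a connection on $L|_U$. Indeed, pairs exist locally and each defines a retraction. Two pairs differ by a symmetric trace-free tensor $\Gamma(\xi,\eta)$ and a $1$-form $\gamma$. They define the same retraction when $\Gamma(\xi,\eta)+\gamma(\xi)\eta=\beta(\eta)\xi$ for some $1$-form $\beta$. The two traces give $2\gamma=\beta$ and $\gamma=2\beta$, so $\gamma=0$ and $\Gamma=0$. Both pairs and retractions form torsors under bundles of rank $6$, so the correspondence is bijective. We obtain connections with $\nabla v=e\cdot\id$.

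We next show that $D$ is an ADE configuration. Since $P^2$ is large, no divisor of bounded $P$-degree has positive square. If $D$ is not negative definite, it therefore contains a curve of arithmetic genus one or an extended Dynkin configuration. This gives an elliptic fiber $F$ with $P\cdot F$ bounded. Every component $\Gamma$ of $D$ or of $N$ has $F\cdot\Gamma=0$, since otherwise $(2F+\Gamma)^2>0$. So a general fiber lies in $U$, and $0<L\cdot F=P\cdot F<p$. But a line bundle with a connection on a smooth complete curve has degree divisible by $p$. This is a contradiction.

For a component $\Gamma$ of $D$, the number $P\cdot\Gamma$ is bounded. So is $N\cdot\Gamma$, by Cauchy--Schwarz in $P^\perp$. Hence $L\cdot\Gamma$ and the number of zeros of $v$ on $\Gamma$ are bounded. This proves (1).

The curvature $\rho$ of $L|_U$ is a constant multiple of $\omega$. Differentiating $\nabla v=e\cdot\id$ and contracting gives
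$$\nabla_ie=\sum_l(\operatorname{Ric}_{il}+\rho_{il})v^l.$$
At a radial zero we get $\nabla_m\nabla_ie=(\operatorname{Ric}_{im}+\rho_{im})e$. The Ricci tensor of a symplectic connection is symmetric, so antisymmetrizing gives $\rho_{mi}e=2\rho_{im}e$. Since $e\neq0$ there, $\rho=0$. Finally, the $p$-curvature of a flat line bundle is a $1$-form on $U^{(p)}$, and it vanishes by \eqref{noforms}.
\end{proof}

\section{The abelian cover}\label{cover}

In this section and the next we assume that $P^2>c_0$. Let $X'$ be the contraction of the configuration $D$ of Proposition \ref{connection}.

\begin{prop}\label{abelian}
We have $X'=A/G$, where $A$ is a supersingular abelian surface, $G$ has bounded order, and the cover is \'etale over $U$.
\end{prop}
\begin{proof}
Let $\sX$ be the smooth tame stack with coarse space $X'$ and stabilizers $G_i$. Riemann--Roch \cite{Toen} gives, for $0\leq m<p$,
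$$\chi(\sX,\Sym^mT_\sX)=q_m\,c_2(T_\sX)+\sum_i\frac1{|G_i|}\sum_{1\neq g\in G_i}\frac{\operatorname{tr}\Sym^m(g)}{\det(1-g)}.$$
Here the $q_m$ are universal rational numbers with $q_0=1/12$, and eigenvalues are lifted to characteristic zero. The case $m=0$ shows that $c_2(T_\sX)$ has bounded numerator and denominator.

In the projective bundle of $T_\sX\oplus\sO$, the points with nontrivial stabilizer form a locus of dimension at most $1$. Intersect two general very ample divisors from its coarse space, of fiber degree prime to $p$. The result is a smooth projective surface mapping to $\sX$ with degree prime to $p$. The connection on $T_U$ extends to $\sX$ and pulls back to this surface. There the Atiyah class vanishes, so the second Chern number is divisible by $p$. Hence $c_2(T_\sX)=0$.

Let $m>0$ be a bounded even multiple of all the $|G_i|$. Then $\operatorname{tr}\Sym^m(g)$ is $m+1$ for $g=-1$, and $1$ for the other $g\neq1$. The denominators $\det(1-g)$ are positive, so $\chi(\Sym^mT_\sX)\geq\chi(\sO)=2$. The bundle is self-dual, so it has a nonzero section.

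Factor this section on $U$ into a divisor and irreducible binary forms $s_i\in\HH^0(U,\Sym^{m_i}T_U\otimes\Lambda_i)$. By Corollary \ref{semistable}, each $\Lambda_i$ is pseudoeffective on $X'$. Their sum is minus an effective divisor, so each is numerically trivial. If $m_1=1$, apply Lemma \ref{cyclic}.

If $m_1\geq2$, the discriminant of $s_1$ is a nonzero section of a power of $\Lambda_1$, so it vanishes nowhere on $U$. On an \'etale Galois cover of bounded degree, two conjugate roots of $s_1$ then split the tangent bundle as $\Lambda\oplus\Lambda^{-1}$. The summands have the same degree against an ample class from $X'$, so that degree is zero. Also $\Lambda^2=-c_2=0$. Thus $\Lambda$ is numerically trivial. This cover is either abelian already or satisfies the hypothesis of Lemma \ref{cyclic}.

In all cases we obtain an abelian cover of bounded degree. Its Galois closure $A$ is again an abelian surface. The group $G$ has order prime to $p$ and acts trivially on $\HH^2(A,\sO)$. It therefore acts trivially on the formal Brauer group, and on the part of $\HH^2_{\rm cris}(A)[1/p]$ of slope less than $1$. The invariants embed in $\HH^2_{\rm cris}(X)[1/p]$, which has pure slope $1$. So $A$ is supersingular.
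\end{proof}

Let $\Xi\subset A$ be the preimage of the singular locus of $X'$, a set of bounded size. The line bundle $L|_U$, the connections, and the sections $v$ and $e$ pull back and extend across $\Xi$. Write $L_A$ for the resulting line bundle. It is ample, and by Cartier descent it is a $p$th power. In particular,
$$n:=L_A^2\geq2p^2.$$

\begin{prop}\label{normal}
All $n$ zeros of $v$ on $A$ are radial. There are a basis $\omega_1,\omega_2$ of $\HH^0(A,\Omega^1)$ with dual basis $\partial_1,\partial_2$, a scalar $\eps$, and functions $\xi_1,\xi_2\in k(A)$ such that
$$d\xi_i=\omega_i,\qquad v/e=\xi_1\partial_1+(\xi_2-\eps\xi_1^2/2)\,\partial_2.$$
\end{prop}
\begin{proof}
Write $v=f\partial_1+g\partial_2$ in any constant basis. The connection on $T_A$ is $d+\Gamma$ with $\Gamma$ constant. By \eqref{system}, the span of $f,g,e$ in $\HH^0(A,L_A)$ is stable under $\nabla_{\partial_1}$ and $\nabla_{\partial_2}$. Looking at a radial zero shows that this span has dimension $3$.

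At a nonradial zero, $e$ vanishes as well. In a horizontal trivialization the ideal $(f,g,e)$ is stable under all derivations, so it has order at least $p$. On the other hand, Proposition \ref{connection}(1) gives $n=|G|L^2+O(1)$, and it provides $|G|L^2+O(1)$ radial zeros. The total length of the zeros is $n$, so there is no nonradial zero.

The operators $\nabla_{\partial_1},\nabla_{\partial_2}$ on our span commute. They are nilpotent, because the $p$-curvature is zero and $A$ is supersingular. So the span contains a nonzero horizontal section. Its derivative at a radial zero shows that it is a multiple of $e$. Modulo $e$, the operators are given by the matrices $-\Gamma(\partial_i,\cdot)$, so these commute and are nilpotent. As $\Gamma$ is symmetric, it equals $\eps\,\omega_1\otimes\omega_1\otimes\partial_2$ in a suitable basis. The equation $\nabla(v/e)=\id$ now reads
$$d(f/e)=\omega_1,\qquad d(g/e)=\omega_2-\eps(f/e)\,\omega_1.$$
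Take $\xi_1=f/e$ and $\xi_2=g/e+\eps\xi_1^2/2$.
\end{proof}

\section{The second step of the tower}\label{second}

We now show that a tower beginning with the foliation of Proposition \ref{normal} cannot end in a rational surface. We encode the second foliation in a function $c$ on $A$, bound the degree of $c$, and show that $c$ depends only on the slope of the first foliation. This will contradict the vanishing of Frobenius on $\HH^1(A,\sO)$.

Put $\cK_i'=k(A)^{p^i}(b)$, a Galois extension of $\cK_i$ with group $G$. All intersection numbers in this section are computed over $k(A)$. Define
$$\phi=g/f=\xi_2/\xi_1-\eps\xi_1/2,\qquad u=\partial_1+\phi\,\partial_2,\qquad s=\phi+\eps\xi_1.$$
Then $\ker u=\cK_1'$, $u\xi_1=1$ and $u\phi=-\eps$. So $s\in\cK_1'$. Also $s\notin k(A)^p$, since $\xi_1,\xi_2$ is a $p$-basis.

Let $\tilde u$ be the derivation of $\cK_1'$ with kernel $\cK_2'$ and $\tilde u(\xi_1^p)=1$. As in \eqref{frob}, $\tilde u(h^p)=(uh)^p$ for $h\in k(A)$. Put $\bL_0'=\bL(u)$ and $\bL_1'=\bL(\tilde u)$.

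For $z\in A$ let $E_z=[\mathfrak m_z]$, and put $\bE=\sum_{z\in\Xi}E_z$ and $\lambda=p|G|$. The extensions $\cK_i'/\cK_i$ are tame, and they ramify only at divisors centered in $\Xi$. Moreover $\cK_1'$ contains the $p$th powers of local coordinates at these points. Comparing differents gives
\begin{equation}\label{compare}
\bL_0\leq\bL_0'\leq\bL_0+|G|\bE,\qquad\bL_1'\leq\bL_1+\lambda\bE.
\end{equation}
Likewise the canonical b-divisor of $k(A)$ lies between $\bK_0$ and $\bK_0+|G|\bE$.

Let $\Sigma$ be the blowup of the zeros of $v$. The polar divisor of $\phi$ is the nef class
$$C=L_A-\sum_{v(z)=0}E_z,\qquad C^2=0,\qquad C\cdot L_A=n.$$
We have $\bL_0'\geq C$, and the trace of $\bL_0'$ on $\Sigma$ is $C$.

The forms $\omega_i$ are killed by the Cartier operator, so they have local regular primitives $x,y$. Write
$$\xi_1=x+\zeta_1^p,\qquad\xi_2=y+\zeta_2^p.$$
The local rational functions $\zeta_i$ are well defined up to regular functions, so they define classes in $\HH^1(A,\sO)$. The group scheme $A$ acts trivially on this space, and hence so do the $\partial_j$. There are therefore $\wp_{ij}\in k(A)$ with $\wp_{ij}-\partial_j\zeta_i$ everywhere regular. Put $\wp_i=\wp_{i1}+\phi\,\wp_{i2}$ and
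\begin{equation}\label{defc}
c=\tilde u(s)\,\xi_1+\phi\,\wp_1^p-\wp_2^p\in k(A).
\end{equation}
Then $uc=\tilde u(s)-\eps\wp_1^p$ lies in $\cK_1'$, so $u^2c=0$. Let $Q$ be the polar b-divisor of $c$. It is Cartier and nef.

\begin{lem}\label{poles}
We have $pC\leq\bL_1'$ and $Q\leq2\bL_1'$.
\end{lem}
\begin{proof}
Fix a prime divisor $E$ of $k(A)$, and choose $x,y$ regular at its center. Let $l$ be the coefficient of $\bL_1'$ at $E$, and let $m=\max\{0,-w_E(\phi)\}$. From $\tilde u(x^p)=1$ and $\tilde u(y^p)=\phi^p$ we get $l\geq pm$. This is the first claim.

The functions
\begin{align*}
r_1&=\phi+\eps x=s-\eps\zeta_1^p,\\
r_2&=y-\phi x-\eps x^2/2=s\zeta_1^p-\zeta_2^p-\eps\zeta_1^{2p}/2
\end{align*}
lie in $\cK_1'$ and have valuation at least $-m$. A direct computation gives
$$\tilde ur_2+x\,\tilde ur_1=\tilde u(s)\,\xi_1+\phi\,(u\zeta_1)^p-(u\zeta_2)^p.$$
This differs from $c$ by a polynomial in $\phi$ of degree at most $p+1$ with regular coefficients.

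If $m=0$, it follows that $w_E(c)\geq-l$. If $m>0$, apply $\tilde u$ to the regular functions $r_i/\phi^p$ and use $\tilde u(\phi^p)=-\eps^p$. This gives $w_E(\tilde ur_i)\geq-l-pm$, and hence $w_E(c)\geq-2l$.
\end{proof}

\begin{lem}\label{degree}
The number $d=Q\cdot C$ is $O(p)$.
\end{lem}
\begin{proof}
For a nef Cartier b-divisor $M$, the class $M-(M\cdot L_A/n)C$ is orthogonal to $L_A$. Cauchy--Schwarz in $L_A^\perp$ gives
\begin{equation}\label{mult}
M\cdot E_z\leq\frac{M\cdot L_A}n+\sqrt{\frac{2(M\cdot L_A)(M\cdot C)}n}.
\end{equation}

We first bound $Q\cdot L_A$. By Lemma \ref{negative} and \eqref{compare},
\begin{equation}\label{K1}
\bK_1-\tfrac12L_A\geq\tfrac12L_A+(p-2)C-\lambda\bE.
\end{equation}
The right side is positive against $L_A$, and its square is at least $(p-2)n-O(p^2)>0$. So it is big. Thus $\cK_1$ is of general type, and Lemma \ref{negative} gives $\bL_1\cdot H<0$.

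Let $Z$ be the minimal model of $\cK_1$. The foliation has no singularities on $\Sigma$, so its quotient is smooth with $b_2=n+6$. The further quotient by $G$ has boundedly many tame quotient singularities, of bounded order. Hence $c_2(Z)\leq n+O(1)$, and Lemma \ref{hodge}(2) gives
$$K_Z\cdot\bL_1\leq p|G|(n+O(1)).$$

We have $K_Z\leq\bK_1$, and the trace of $\bK_1$ on $\Sigma$ is at most $L_A+(p-2)C$. Therefore $K_Z\cdot L_A\leq pn$ and $K_Z\cdot C\leq n$. By \eqref{mult}, $K_Z\cdot\bE=O(n)$.

Next, $\frac12L_A\leq K_Z$. Indeed, \eqref{K1} gives this inequality for the traces on the normalization of $Z$ in $k(A)$, and a nef divisor is at most the pullback of its trace. Combining these facts with Lemma \ref{poles} and \eqref{compare}, we get
$$\tfrac12\,Q\cdot L_A\leq Q\cdot K_Z\leq2(\bL_1+\lambda\bE)\cdot K_Z\leq O(pn).$$
By \eqref{mult}, it follows that $Q\cdot\bE=O(p+\sqrt{pd})$.

Finally, $pC+Q-3\lambda\bE\leq3\bL_1$, and the left side is positive against $L_A$. By Lemma \ref{hodge}(1) its square is at most $0$. Expanding gives
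$$2pd\leq6\lambda\,(pC+Q)\cdot\bE+9\lambda^2|\Xi|=O(p^2+p\sqrt{pd}).$$
Hence $d=O(p)$.
\end{proof}

Let $\tau$ be an indeterminate, and let $C_\tau\subset A_{k(\tau)}$ be the curve $g=\tau f$. It is the generic fiber of $\phi:\Sigma\to\P^1$. So it is regular and integral, its class is $L_A$, and its function field is $k(A)$ with $\tau=\phi$.

\begin{lem}\label{slope}
The function $c$ lies in $k(\phi)$.
\end{lem}
\begin{proof}
The polar divisor $\Delta$ of $c$ on $C_\tau$ has degree $d$. The kernel of the surjection $(1,c):\sO^2\to\sO_{C_\tau}(\Delta)$ is a rank $2$ bundle with $c_1=-L_A$ and $c_2=d$. Since $n>4d+2$, it is not slope semistable for $L_A$. Indeed, a geometrically stable bundle would violate $\chi(\End)\leq2$, and a strictly semistable one would violate the Hodge index theorem.

Its maximal destabilizing subsheaf $\sO(-D_0)$ is defined over $k(\tau)$. It satisfies $L_A\cdot D_0<n/2$ and $D_0\cdot(L_A-D_0)\leq d$. The Hodge index theorem gives $D_0^2\leq L_A\cdot D_0/2$, so $L_A\cdot D_0\leq2d$. The two components of $\sO(-D_0)\to\sO^2$ cannot both vanish on $C_\tau$. Thus $c$ is the restriction of a rational function $\tilde c$ on $A_{k(\tau)}$ whose polar divisor has $L_A$-degree at most $2d$.

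The derivation
$$\delta=\partial_1+\tau\partial_2-\eps\,\partial_\tau$$
is tangent to $C_\tau$ and induces $u$ on it. So $\delta^2\tilde c$ vanishes on $C_\tau$. Its polar divisor has degree at most $6d<n$, and therefore $\delta^2\tilde c=0$.

Suppose that $\tilde c$ has a pole of order $m$ along a prime divisor $\Gamma$. Since $p$ divides $L_A$ and $d=O(p)$, both $m$ and $(L_A/p)\cdot\Gamma$ are bounded. As $m(m+1)\neq0$ in $k$, the equation $\delta^2\tilde c=0$ forces $\delta$ to be tangent to $\Gamma$. Thus $\delta$ lifts to $\sO(\Gamma)$.

This line bundle comes from $A$, so $\partial_\tau$ lifts to it as well. Hence $\partial_1+\tau\partial_2$ lifts, which means that it is killed by the differential of the homomorphism $A\to A^\vee$ defined by $\Gamma$. This homomorphism is defined over $k$, so its differential is zero.

If $\Gamma^2>0$, the homomorphism is an isogeny of bounded degree, hence \'etale. If $\Gamma^2=0$, then $\Gamma$ is numerically a bounded multiple of an elliptic curve, and the kernel is smooth of dimension $1$. Both are contradictions. So $\tilde c$ has no poles, and $\tilde c\in k(\tau)$.
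\end{proof}

\begin{prop}\label{bounded}
The case $P^2>c_0$ does not occur.
\end{prop}
\begin{proof}
Equation \eqref{defc} can be written as
$$c-\xi_1\,uc=s\,\wp_1^p-\wp_2^p.$$
If $\eps=0$, then $uc=0$ and $s=\phi$. Comparing coefficients in the basis $1,\phi,\dots,\phi^{p-1}$ of $\cK_1'$ over $k(A)^p$ gives $\wp_1^p\in k(\phi^p)$. If $\eps\neq0$, then $u^2c=0$ gives $c=\alpha+\beta\phi$ with $\alpha,\beta\in k(\phi^p)$. The left side is then $\alpha+\beta s$, so $\wp_1^p=\beta$. In both cases
$$\wp_{11}+\phi\,\wp_{12}=\gamma(\phi)$$
for some rational function $\gamma$.

Since $\xi_1=f/e$, the poles of $\zeta_1$ have $L_A$-degree at most $n/p$. So the function $\wp_{11}+\tau\wp_{12}-\gamma(\tau)$ has poles of degree at most $2n/p<n$. It vanishes on $C_\tau$, hence identically. Thus $\wp_{11}$ and $\wp_{12}$ are constant, and $d\zeta_1$ is regular.

Being killed by the Cartier operator, $d\zeta_1$ is locally the differential of a regular function. So $\zeta_1$ is locally a $p$th power plus a regular function, and its class in $\HH^1(A,\sO)$ lies in the image of Frobenius.

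The kernel of Frobenius on $\HH^1(A,\sO)$ is the space of locally exact global $1$-forms, which contains $\omega_1$ and $\omega_2$. So Frobenius is zero, and the class of $\zeta_1$ vanishes. There is then $\zeta\in k(A)$ with $\xi_1-\zeta^p$ everywhere regular. This gives $\omega_1=0$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We now know that $X$ is a K3 surface, that $L$ is big, and that $P^2\leq c_0$.

\begin{lem}\label{family}
There is a scheme $S$ of finite type over $\Z$, independent of $p$, with the following property. It carries a projective family of K3 surfaces, a line bundle, and a twisted vector field with isolated zeros in each fiber, and $(X,L,v)$ is a geometric fiber of this family.
\end{lem}
\begin{proof}
Choose a bounded $m$ with $mP$ integral. Let $\rho$ be the sum of the positive roots in the ADE configuration of all curves orthogonal to $P$. Then $\rho\cdot\Gamma=-2$ for these curves. For any other $(-2)$-curve, Cauchy--Schwarz in $P^\perp$ gives $\rho\cdot\Gamma=O(mP\cdot\Gamma)$. So $M=m'mP-\rho$ is ample for some bounded $m'$.

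The numbers $M^2$, $L\cdot M$ and $L^2$ are bounded. The divisor $3M$ is very ample, and $L$ plus a bounded multiple of $M$ is effective. Finitely many Hilbert schemes therefore parametrize the pairs $(X,L)$. The sections $v$ form a scheme of finite type over them.
\end{proof}

We recall the classification of foliations on complex projective surfaces, due to McQuillan, Brunella and Mendes \cite{McQ,Bru}. After blowing up, the singularities are \emph{reduced}: the eigenvalues $\alpha,\beta$ of the linear part satisfy $i\alpha\neq j\beta$ for all positive integers $i,j$. If the canonical class of the reduced foliation is not big, then one of the following holds.
\begin{enumerate}
\item[(a)] The foliation is a fibration of genus $0$ or $1$, or it is transverse to the general fiber of such a fibration.
\item[(b)] Its pullback under some generically finite dominant rational map from a smooth projective surface is generated by a global vector field.
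\item[(c)] It is an isotrivial fibration of genus at least $2$.
\item[(d)] It is a Hilbert modular foliation. The surface is then birational to a quotient of the bidisk by an irreducible lattice.
\end{enumerate}
On a surface that is not uniruled, (d) holds exactly when the canonical class of the reduced foliation has Kodaira dimension $-\infty$.

\begin{prop}\label{spread}
Let $S'\subset S$ be an integral locally closed subscheme dominating $\Spec\Z$. There are a dense open subset of $S'$ and a number field such that $(X,L,v)$ is not a fiber over that subset when $p$ splits completely in that field.
\end{prop}
\begin{proof}
We may shrink $S'$. By Chevalley's theorem we may also replace it by any integral scheme of finite type dominating it. Embed its function field in $\mathbf C$, and let $(X_0,L_0,v_0)$ be the resulting fiber.

Suppose first that $L_0$ is not big. Then $L_0\cdot M\leq0$ for some nonzero nef divisor $M$; when $L_0$ is pseudoeffective this follows from its Zariski decomposition. On a K3 surface $M$ is semiample, so it is nef on all fibers after shrinking $S'$. The line bundle is then big on no fiber, and we are done.

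So assume that $L_0$ is big. Spread out a blowup $\widetilde X_0$ on which the foliation is reduced, together with its singular points.

\emph{The canonical class of the reduced foliation is big.} Write it as an ample $\Q$-divisor $M$ plus an effective one. Let $l$ be the number of singular points, and choose an integer $m\geq2$ with $m>2l/M^2$. At each singular point there are coordinates in which
$$v(x)\in\alpha x+x\mathfrak m+\mathfrak m^m,\qquad v(y)\in\beta y+y\mathfrak m+\mathfrak m^m.$$
Indeed, the only obstructions are the resonances $\alpha=j\beta$ and $\beta=j\alpha$. Spread all this out, and invert $i\alpha-j\beta$ for $1\leq i,j\leq m$.

Suppose that $X$ is a fiber, and let $E$ be a prime divisor over one of these points. We have $v^p=hv$, and $h$ is a unit because the linear part is not nilpotent. By Lemma \ref{order}, $a_E\leq1$.

Suppose that $a_E=1$ and that $w_E(x),w_E(y)<m$. Then \eqref{dlog} shows that $\alpha=w_E(x)\theta$ and $\beta=w_E(y)\theta$ for some $\theta\in k(E)$. This gives $w_E(y)\alpha=w_E(x)\beta$, which we have excluded. Hence $a_E\leq w_E(\mathfrak c)/m$ for the ideal $\mathfrak c=(xy,x^m+y^m)$, of multiplicity $2m$.

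Over the other points $a_E\leq0$. So $M-\frac1m\sum[\mathfrak c]\leq\bL_0$, and this class has square $M^2-2l/m>0$. This contradicts Lemma \ref{hodge}(1).

\emph{Cases (a) and (b).} These contradict the bigness of $L_0$. There is no fibration of genus $0$. The general fiber $F$ of a genus one fibration has $K_{\widetilde X_0}\cdot F=0$, so it misses the exceptional curves, and then $L_0\cdot F=0$.

In (b) the covering surface is not uniruled, so its $\Aut^0$ is an abelian variety. Either the orbits of the vector field are elliptic curves, and we are in case (a), or the cover is an abelian surface. In the latter case the map to $X_0$ is \'etale outside a finite set, and the pullback of $L_0$ is trivial there. So $X_0$ is covered by curves of $L_0$-degree zero.

\emph{Case (c).} Here $X_0$ is birational to $(B_1\times B_2)/G$, with a finite group $G$ acting faithfully on both curves, and the foliation is tangent to $B_1$ \cite{Ser}. Spread out these data and invert $|G|$. Let $\mathfrak K_1$ be the algebraic closure of $\Q$ in the function field of $S'$. We may assume that $S'$ maps to $\Spec\sO_{\mathfrak K_1}$ with geometrically connected fibers.

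Suppose that $p$ splits completely in $\mathfrak K_1$ and that $X$ is the fiber at $q\in S'(k)$. Then
$$\cK_1=k\bigl(B_{1,q}^{(p)}\times B_{2,q}\bigr)^G.$$
The $G$-curve $B_{1,q}^{(p)}$ is $B_{1,q'}$, where $q'$ is the Frobenius conjugate of $q$. The residue field of $\sO_{\mathfrak K_1}$ below $q$ is $\mathbf F_p$, so $q$ and $q'$ lie in the same connected geometric fiber.

As $t$ varies in this fiber, the surfaces $(B_{1,t}\times B_{2,q})/G$ have locally constant tame cyclic quotient singularities. Their minimal resolutions form a smooth family. Kodaira dimension is constant in smooth families of surfaces \cite{KU}, so $\cK_1$ has Kodaira dimension $0$ and $\chi(\sO)=2$. It is the function field of a K3 surface, contrary to \eqref{minimal}.

\emph{Case (d).} This case does not depend on the chosen embedding into $\mathbf C$. Irreducible lattices in $\operatorname{PSL}_2(\mathbf R)^2$ are arithmetic \cite{Mar}, so they form countably many conjugacy classes. The very general complex fibers over $S'$ therefore fall into countably many isomorphism classes, and the family is isotrivial. We may thus assume that it is the base change of a smooth model of one K3 surface $Y$ over a number field $\mathfrak K_1$. Enlarge $\mathfrak K_1$ so that its absolute Galois group acts trivially on $\HH^2(Y_{\overline{\Q}},\mu_3)$.

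Suppose that $p$ splits completely in $\mathfrak K_1$ and that $X$ is a fiber. Then $X$ comes from a reduction $Y_p$ over $\mathbf F_p$. Frobenius acts on $\NS(X)$ with finite order and trivially modulo $3$, hence trivially. As $\NS(X)$ has rank $22$, the crystalline Frobenius on $\HH^2(Y_p/\Z_p)$ is multiplication by $p$. This contradicts Mazur's theorem \cite{Maz} that the elementary divisors of Frobenius recover the Hodge numbers, since $h^{0,2}=1$. (The impossibility of such a surface over $\mathbf F_p$ was noticed by Artin \cite{Ar74}.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Noetherian induction, $S$ is covered by finitely many of the subsets provided by Proposition \ref{spread}, together with its fibers over finitely many primes. Let $\mathfrak K$ contain the corresponding number fields. Adjoin enough roots of unity that every completely split prime satisfies our conventions and avoids those finitely many primes.

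Suppose that some K3 surface in such a characteristic is purely inseparably uniruled. By Propositions \ref{big} and \ref{bounded} and Lemma \ref{family}, the triple $(X,L,v)$ chosen in Section \ref{towers} is a geometric fiber over $S$. By Proposition \ref{spread}, it is not. This contradiction proves the theorem.
\end{proof}

\end{document}
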